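\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the real and complex chromatic roots of almost all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limiting distribution of the chromatic roots of
almost all graphs. For every $p\in(0,1)$ and every quasirandom
sequence of graphs of density $p$, the chromatic roots, divided by
the order $n$, converge in distribution to a measure which depends
only on $p$. The number of real chromatic roots is $(c_p+o(1))n$ for
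an explicit constant $c_p\in(0,1)$, and most of them are
exponentially close to distinct integers. For the random graph
$G(n,p)$, the largest real chromatic root is also $(c_p+o(1))n$.
In particular, about $29.4\%$ of the chromatic roots of almost every
graph are real. As $p\to0$, we have $c_p/p\to1$ and the limit
measure concentrates on a circle. It also follows that the bound
$O(t\sqrt{\log t})$ of Woodall and Thomassen for the real chromatic
roots of $K_t$-minor-free graphs has the correct order.
\end{abstract}

{\bf Mathematics Subject Classifications}: 05C31, 05C80, 30C15

\section{Introduction}

For a simple graph $G$ of order $n$, the roots of the chromatic
polynomial $P(G,\lambda)$ are its {\it chromatic roots}. We always
count them with multiplicity. Let $\nu(G)$ be the number of real
chromatic roots, let $\rho(G)$ be the largest of them, and let
$\mu_G$ be the probability measure on $\C$ which puts mass $1/n$ at
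$\lambda/n$ for each chromatic root $\lambda$.

Every chordal graph has $\nu(G)=n$. Kung and Royle~\cite{kung}
proved that the duals of chordal plane graphs are the only
bridgeless graphs whose flow roots are all integers.
Dong~\cite{dong} asked whether ``integers'' can be replaced by
``real numbers'', and Zhang and Dong~\cite{zhang} recently showed
that it can. So real-rootedness is now understood for all flow
polynomials, and hence for chromatic polynomials of planar graphs.

Much less is known for chromatic polynomials of general graphs. Some
non-chordal graphs have $\nu(G)=n$ (see~\cite{dong}), and
Woodall~\cite{woo77} found that very unbalanced complete bipartite
graphs have real chromatic roots near many integers. For almost
every graph we have
\[
(1+o(1))\frac{n}{2\log_2n}\le \nu(G)\le n-2 .
\]
The lower bound only counts the roots $0,1,\dots,\chi(G)-1$
(see~\cite{bol}), and the upper bound is due to Brown and
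Wagner~\cite{brown}. We know of no better bounds. On the other hand,
the computations of Van Bussel et al.~\cite{bussel}, on random
graphs with up to $30$ vertices, indicate that the roots follow a
very regular pattern. This leads to the following problem.

\begin{prob}\label{prob1}
How many chromatic roots of a typical graph are real, and how are
its chromatic roots distributed in the plane?
\end{prob}

The closest earlier result is due to Csikv\'ari, Frenkel, Hladk\'y
and Hubai. It builds on work of Ab\'ert and Hubai~\cite{abert} on
sparse graphs.

\begin{theo}[\cite{cfhh}]\label{th-cfhh}
If $(G_n)$ converges in the sense of dense graph limits, then
$\int\zeta^k\,d\mu_{G_n}(\zeta)$ converges for every integer
$k\ge0$.
\end{theo}

They also raised the question of whether the measures themselves
converge. These moments do not determine a measure on $\C$. For
example, they do not distinguish a point mass at $0$ from the
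uniform measure on a circle about $0$.

In this paper we solve Problem~\ref{prob1}. Fix $p\in(0,1)$ and put
$y=1-p$. A sequence of graphs $G_n$ of order $n\to\infty$ is
{\it $p$-quasirandom}~\cite{cgw} if, uniformly over all
$S,T\subseteq V(G_n)$, the number of adjacent pairs in $S\times T$
is $p|S||T|+o(n^2)$. The random graphs $G(n,p)$ form such a sequence
with probability $1$, and the Paley graphs form one with $p=1/2$.

The answer involves the entire function
\begin{equation}\label{eq-E}
E(z)=\sum_{k\ge0}y^{\binom k2}\frac{z^k}{k!},
\end{equation}
whose zeros are $-x_1,-x_2,\dots$ with $0<x_1<x_2<\cdots$. For $c>0$
let
\begin{equation}\label{eq-g}
\begin{split}
g_0(c)&=\min_{x>0}\,\bigl(c\log E(x)-\log x\bigr),\\
g_1(c)&=\max_{x_1<x<x_2}\bigl(c\log|E(-x)|-\log x\bigr).
\end{split}
\end{equation}
Let $c_p$ be the smallest positive solution of $g_0(c)=g_1(c)$,
which exists by Lemma~\ref{le-cp}. Numerically,
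$c_{1/2}\approx0.294$. We can now state the main theorem.

\begin{theo}\label{main}
Let $0<p<1$. Then $0<c_p<1$, and there is a probability measure
$\mu_p$ on $\C$, whose support is compact and has area zero, such
that the following hold for every $p$-quasirandom sequence $(G_n)$.
\begin{enumerate}
\item $\mu_{G_n}$ converges weakly to $\mu_p$.
\item The restriction of $\mu_p$ to $\R$ is Lebesgue measure on
$[0,c_p]$, and $\nu(G_n)=(c_p+o(1))n$.
\item For every $\varepsilon>0$ there is $\delta>0$ such that, for
large $n$, all but at most $\varepsilon n$ of the integers in
$[0,c_pn]$ are within $e^{-\delta n}$ of a simple real chromatic
root of $G_n$.
\end{enumerate}
Moreover, $\rho(G(n,p))/n$ converges to $c_p$ in probability.
\end{theo}

Part (i) is proved in Theorem~\ref{th-limit}, which also gives a
formula for the logarithmic potential of $\mu_p$. Parts (ii) and
(iii) are proved in Theorem~\ref{th-real}, and the last statement is
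Theorem~\ref{th-random}. For small densities the answer takes a
simple form.

\begin{theo}\label{th-small}
As $p\to0$, we have $c_p/p\to1$, and the image of $\mu_p$ under
$\zeta\mapsto\zeta/p$ converges weakly to the measure
$(1+\cos\theta)\,d\theta/2\pi$ on the unit circle $\{e^{i\theta}\}$.
\end{theo}

\noindent{\bf Remark}: Sokal~\cite{sok05} conjectured that no real
chromatic root exceeds the maximum degree. By Theorems~\ref{main}
and~\ref{th-small}, random graphs of small fixed density come
arbitrarily close to this bound in ratio.

\medskip

Almost every graph has chromatic number $o(n)$. So all but $o(n)$ of
the roots in Theorem~\ref{main}~(iii) are non-integral, and hence
irrational.

\begin{cor}\label{cor-all}
Almost every graph of order $n$ has $(c_{1/2}+o(1))n$ irrational
real chromatic roots and $(1-c_{1/2}+o(1))n$ non-real chromatic
roots.
\end{cor}

Woodall~\cite{woo97} and Thomassen~\cite{tho97} showed that
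$\rho(G)\le d$ if every simple minor of $G$ has a vertex of degree
at most $d$. By the theorem of Kostochka~\cite{kos} and
Thomason~\cite{thom}, this gives $\rho(G)=O(t\sqrt{\log t})$ when
$G$ has no $K_t$-minor. The largest complete minor of almost every
graph has order $(1+o(1))n/\sqrt{\log_2n}$ (see~\cite{bce}), so
Theorem~\ref{main} supplies a matching lower bound.

\begin{cor}\label{cor-minor}
The supremum of the real chromatic roots of $K_t$-minor-free graphs
is $\Theta(t\sqrt{\log t})$.
\end{cor}

The expected value of $P(G(n,p),\lambda)$ is
$n!\,[z^n]E(z)^\lambda$, which is a contour integral. We show that
the chromatic polynomial of each individual quasirandom graph is
given by the same integral, with an extra holomorphic factor of
subexponential size. The main difficulty is that this factor might
cancel the contribution of the dominant saddle point. We rule this
out by applying the maximum principle on the set of all saddle
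points.

Three of our tools are borrowed. The topological form of the saddle
point method is standard (see~\cite{pem}), compactness of
subharmonic functions was applied to chromatic roots by
Sokal~\cite{sok04}, and the orthogonal expansion in
Theorem~\ref{th-random} is of the kind used by Janson~\cite{jan}.

\section{Basic results on chromatic polynomials and on $E(z)$}

We need one bound on chromatic roots.

\begin{theo}[\cite{sok01}]\label{th-sokal}
If $G$ has maximum degree $\Delta$, then every chromatic root of $G$
has modulus at most $8\Delta$.
\end{theo}

For a graph $G$ on $\{1,\dots,n\}$, let
$I_G(\mathbf t)=\sum_S\prod_{v\in S}t_v$, where $S$ runs over the
independent sets of $G$. The next identity is well known
(see~\cite{scott}). Both sides are polynomials in $\lambda$, and
both count proper colourings when $\lambda$ is a positive integer.

\begin{lem}\label{le-coef}
$P(G,\lambda)=[t_1\cdots t_n]\,I_G(\mathbf t)^\lambda$ for all
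$\lambda\in\C$.
\end{lem}

The function $E$ has order zero and satisfies $E'(z)=E(yz)$.

\begin{lem}[\cite{mfb}]\label{le-zeros}
$E$ has infinitely many zeros, and they are all real, negative and
simple.
\end{lem}

Thus $E(z)=\prod_j(1+z/x_j)$ and $\sum_j1/x_j=1$. In particular, for
$x>0$ the modulus $|E(xe^{i\theta})|$ is strictly decreasing in
$|\theta|\in[0,\pi]$. Put
\[
D=\C\setminus\{-x_1,-x_2,\dots\},\qquad
\psi(z)=\frac{zE'(z)}{E(z)}=\sum_{j\ge1}\frac z{z+x_j}.
\]
Note that $\psi'>0$ on $D\cap\R$. The zeros $-x_j/y$ of $E'$
interlace those of $E$, so
\begin{equation}\label{eq-gap}
x_{j+1}>x_j/y\qquad(j\ge1).
\end{equation}

The derivative of $c\log|E(\pm x)|-\log x$ is $(c\psi(\pm x)-1)/x$.
Now $\psi(x)$ increases from $0$ to $\infty$ on $(0,\infty)$, and
$\psi(-x)$ decreases from $\infty$ to $-\infty$ on $(x_1,x_2)$. So
the two extrema in (\ref{eq-g}) are attained at unique points
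$s_0=s_0(c)$ and $s_1=s_1(c)$, and $\psi(s_0)=\psi(-s_1)=1/c$.

\begin{lem}\label{le-cp}
The equation $g_0(c)=g_1(c)$ has a smallest positive solution $c_p$,
and the following hold for $c>0$:
\begin{enumerate}
\item if $c<c_p$, then $s_1<s_0$ and $g_1(c)>g_0(c)$;
\item if $c>c_p$ and $s_1\le s_0$, then $g_1(c)<g_0(c)$;
\item if $s_0>x_1$, then the maximum of $c\log|E(-x)|-\log x$ on
$(x_1,s_0]$ can be attained only at $s_0$ or at $s_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\beta=1/c$ and
\[
d(\beta)=\beta\,(g_1(c)-g_0(c))
=\log|E(-s_1)|-\log E(s_0)+\beta\log(s_0/s_1).
\]
Then $d'(\beta)=\log(s_0/s_1)$, which increases strictly from
$-\infty$ to $\infty$. At the zero $\beta_0$ of $d'$ we have
$s_0=s_1$, so $d(\beta_0)<0$. Hence $d$ has a largest zero
$\beta_p>\beta_0$, with $d<0$ on $[\beta_0,\beta_p)$ and $d>0$ on
$(\beta_p,\infty)$. This proves (i) and (ii) with $c_p=1/\beta_p$.

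For (iii), give each integer $k\ge0$ the probability
$y^{\binom k2}s_0^k/(k!\,E(s_0))$. The mean of $k$ is
$\psi(s_0)=\beta$, and the mean of $y^k$ is
$E(ys_0)/E(s_0)=\beta/s_0$. So $s_0<\beta y^{-\beta}$ by Jensen's
inequality. Suppose that the maximum is attained at
$x\notin\{s_0,s_1\}$. Then $\psi(-x)=\beta$ and $x_2<x<s_0$. Thus
$|E(-yx)|=(\beta/x)|E(-x)|$, and
\[
|E(-yx)|\,(yx)^{-\beta}
=\frac{\beta y^{-\beta}}{x}\,|E(-x)|\,x^{-\beta}
>|E(-x)|\,x^{-\beta}.
\]
Since $yx>x_1$ by (\ref{eq-gap}), this contradicts the choice of
$x$.
\end{proof}

For a compactly supported probability measure $\mu$, we call
\[
u_\mu(c)=1+\int\log|c-\zeta|\,d\mu(\zeta)
\]
its {\it potential}. It is subharmonic, and its Laplacian is
$2\pi\mu$. We use the following standard facts (see
\cite[Section 4.1]{hor} and~\cite{ran}).

\begin{lem}\label{le-sub}
\begin{enumerate}
\item If probability measures $\mu_n$ on a fixed compact set
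converge weakly to $\mu$, then $u_{\mu_n}\to u_\mu$ in
$L^1_{\rm loc}$, and $\limsup u_{\mu_n}(c)\le u_\mu(c)$ for every
$c$.
\item A sequence of subharmonic functions on a domain which is
uniformly bounded above either tends to $-\infty$ locally uniformly,
or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic
function.
\item Two subharmonic functions which agree almost everywhere are
equal. If a subharmonic function is at most a given continuous
function almost everywhere, then this holds everywhere.
\end{enumerate}
\end{lem}

\section{Chromatic roots of quasirandom graphs}\label{sec-limit}

Throughout this section, $(G_n)$ is a $p$-quasirandom sequence, and
we use the following notation:
\begin{enumerate}
\item $X=\{(z,w)\in\C^2: z\ne0,\ e^w=E(z)\}$, which is a covering
surface of $D\setminus\{0\}$;
\item $\gamma_0$ is the positively oriented circle $|z|=x_1/2$,
lifted to $X$ by the branch $w=\log E(z)$ which vanishes at $z=0$;
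\item $f_c=cw-\log z$ for $c\in\C$, a multivalued function on $X$
whose differential is $df_c=(c\psi(z)-1)\,dz/z$;
\item $h_c=\re f_c$ is the {\it height}, which is single-valued;
\item $u_n(c)=\frac1n\log|P(G_n,cn)/n!|$, which differs from the
potential of $\mu_{G_n}$ by a constant tending to $0$.
\end{enumerate}
The potential of $\mu_p$ will turn out to be
\begin{equation}\label{eq-U}
U(c)=\inf_\gamma\,\max_{(z,w)\in\gamma}
\bigl(\re(cw)-\log|z|\bigr),
\end{equation}
where $\gamma$ runs over the cycles homologous to $\gamma_0$ in $X$.

\begin{lem}\label{le-count}
For each fixed $R>0$, we have
$I_{G_n}(\mathbf t)-E(t_1+\cdots+t_n)\to0$ uniformly over all
complex $\mathbf t$ with $\max_v|t_v|\le R/n$.
\end{lem}

\begin{proof}
The homogeneous parts of degree $k$ of both functions have modulus
at most $R^k/k!$, so it suffices to compare them for fixed $k$. Let
$(a_{uv})$ be the adjacency matrix of $G_n$. Up to an error $O(1/n)$
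from repeated vertices, the part of degree $k$ of $I_{G_n}$ is
\[
\frac1{k!}\sum_{v_1,\dots,v_k}t_{v_1}\cdots t_{v_k}
\prod_{i<j}(1-a_{v_iv_j}).
\]
By quasirandomness, $\sum_{u,v}(a_{uv}-p)b_ub'_v=o(n^2)$ uniformly
over complex weights with $|b_u|,|b'_v|\le1$. So the factors
$1-a_{v_iv_j}$ can be replaced by $y$ one at a time, with an error
$o(1)$ at each step.
\end{proof}

\begin{lem}\label{le-amp}
There are functions $\Phi_n(z,c)$ such that, for large $n$ and all
$c\in\C$,
\begin{equation}\label{eq-int}
\frac{P(G_n,cn)}{n!}
=\frac1{2\pi i}\int_{\gamma_0}e^{ncw}z^{-n}\,\Phi_n(z,c)\,
\frac{dz}z .
\end{equation}
For each compact $K\subset D\times\C$, the function $\Phi_n$ is
holomorphic near $K$ for large $n$, and
$\max_K|\Phi_n|\le e^{o(n)}$. For each integer $k\ge0$, the function
$E(z)^k\Phi_n(z,k/n)$ is a polynomial in $z$.
\end{lem}

\begin{proof}
Let $\bar t$ be the mean of $t_1,\dots,t_n$. For $z\in D$ put
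\[
J(z,\mathbf t)=\frac1{E(z)}\,
I_{G_n}\Bigl(\frac zn+t_1-\bar t,\ \dots,\ \frac zn+t_n-\bar t\Bigr).
\]
The arguments of $I_{G_n}$ sum to $z$. By Lemma~\ref{le-count}, for
each fixed $R$ we have $J\to1$ uniformly for $z$ in a compact subset
of $D$ and $\max_v|t_v|\le R/n$. On the set where
$|J(z,\mathbf 0)-1|<1$, use the principal power to define
\[
B_j(z,\lambda)=\sum_{|S|=j}\Bigl[\prod_{v\in S}t_v\Bigr]
J(z,\mathbf t)^\lambda,\qquad
\Phi_n(z,c)=\sum_{j=0}^n\frac{(n-j)!}{n!}\,z^jB_j(z,cn),
\]
where $S$ runs over subsets of $\{1,\dots,n\}$. The assertions about
holomorphy and about integers $k$ are immediate.

If $z=t_1+\cdots+t_n$, then $I_{G_n}(\mathbf t)=E(z)J(z,\mathbf t)$.
Hence Lemma~\ref{le-coef} and the chain rule give
\[
P(G_n,\lambda)=\sum_{j=0}^n\frac{d^{\,n-j}}{dz^{n-j}}
\Bigl(E(z)^\lambda B_j(z,\lambda)\Bigr)\Big|_{z=0},
\]
and (\ref{eq-int}) follows from Cauchy's formula.

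Finally, fix $R$. For $(z,c)\in K$ we have $|J^{cn}|\le e^{o(n)}$ on
the polydisc $\max_v|t_v|\le R/n$. Cauchy's estimate gives
$|B_j(z,cn)|\le\binom nj(n/R)^je^{o(n)}$, so
\[
|\Phi_n(z,c)|\le e^{o(n)}\sum_{j\ge0}\frac{(n|z|/R)^j}{j!}
=e^{n|z|/R+o(n)}.
\]
As $R$ is arbitrary, $\max_K|\Phi_n|\le e^{o(n)}$.
\end{proof}

A homology between two cycles has compact support. So, for large
$n$, the cycle $\gamma_0$ in (\ref{eq-int}) may be replaced by any
fixed homologous cycle.

By Theorem~\ref{th-sokal}, all the measures $\mu_{G_n}$ are
supported in $|\zeta|\le8$. Until Theorem~\ref{th-limit} is proved,
we pass to a subsequence along which they converge weakly, and we
let $u$ be the potential of the limit. Then $u_n\to u$ in
$L^1_{\rm loc}$. For each $\gamma$, the function $\max_\gamma h_c$
is continuous in $c$. So Lemmas~\ref{le-sub} and~\ref{le-amp} give
\begin{equation}\label{eq-upper}
u(c)\le U(c)\qquad\mbox{for all }c\in\C.
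\end{equation}

The reverse inequality comes from the critical points of $f_c$,
which are the points of $X$ with $c\psi(z)=1$. Such a point is
non-degenerate when $\psi'(z)\ne0$. Let
\[
D^*=\{z\in D:\psi(z)\psi'(z)\ne0\}.
\]
This is a connected open set, since its complement is discrete.

For $a\in D^*$ and $c=1/\psi(a)$, there is a local coordinate $t$
near $a$, unique up to sign, in which $f_c(z)-f_c(a)=-t^2$. Here the
branch of $f_c$ does not matter. Write $z=Z_a(t)$. For $a$ in a
sufficiently small disc $B$ and for sufficiently small $r>0$, we can
take $Z_a(t)$ to be holomorphic in both variables near
$\overline B\times\{|t|\le r\}$. Define
\begin{equation}\label{eq-A}
A_n(a)=\frac1{2\pi i}\int_{-r}^re^{-nt^2}\,
\Phi_n\Bigl(Z_a(t),\frac1{\psi(a)}\Bigr)\frac{Z_a'(t)}{Z_a(t)}\,dt .
\end{equation}
Then $A_n$ is holomorphic on $B$, and $|A_n|\le e^{o(n)}$ there.
Other choices of $r$ and of the sign of $t$ change $A_n$ only by a
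sign and by an exponentially small term. For a point $\sigma\in X$
over $a$, let $\alpha(\sigma)$ be the lift of the arc $Z_a([-r,r])$
through $\sigma$.

We say that $\gamma_0$ {\it hangs from}
$\sigma_1,\dots,\sigma_\ell$ {\it at} $c_0$ if these are
non-degenerate critical points of $f_{c_0}$ with a common height
$b$, and $\gamma_0$ is homologous to
\[
m_1\alpha(\sigma_1)+\cdots+m_\ell\,\alpha(\sigma_\ell)+\gamma',
\]
where the $m_i$ are non-zero integers and $\gamma'$ is a chain in
$\{h_{c_0}<b\}$.

Here is a sufficient condition. Suppose that $\gamma_0$ is
homologous to a closed curve whose highest points are exactly the
$\sigma_i$. Suppose also that the curve passes through each
$\sigma_i$ once, smoothly, and with a negative second derivative of
the height. Near $\sigma_i$ it then crosses from one of the two
sectors of $\{h_{c_0}<b\}$ to the other. So $\gamma_0$ hangs from
these points, with $m_i=\pm1$.

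\begin{lem}\label{le-saddle}
Suppose that $\gamma_0$ hangs from $\sigma_1,\dots,\sigma_\ell$ at
$c_0$, with height $b$. Then there are $\delta>0$, a disc $N$ about
$c_0$ and a compact set $K\subset D\times\C$ with the following
properties. Each $\sigma_i$ extends to a holomorphic family
$\sigma_i(c)=(z_i(c),w_i(c))$, $c\in N$, of critical points of $f_c$
of height at least $b-\delta$. Uniformly on $N$,
\begin{equation}\label{eq-saddle}
\frac{P(G_n,cn)}{n!}
=\sum_{i=1}^\ell m_i\,\frac{e^{ncw_i(c)}}{z_i(c)^n}\,A_n(z_i(c))
+O\Bigl(e^{n(b-2\delta)}\max_K|\Phi_n|\Bigr).
\end{equation}
\end{lem}

\begin{proof}
The families exist by the implicit function theorem. Choose $\delta$
so that $h_{c_0}\le b-3\delta$ on $\gamma'$ and at the ends of the
arcs. For $c$ near $c_0$, replace $\alpha(\sigma_i)$ by
$\alpha(\sigma_i(c))$ together with two short paths joining
corresponding ends. If $N$ is small, then $h_c\le b-2\delta$ on
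these paths and on $\gamma'$. Now apply (\ref{eq-int}).
\end{proof}

The next lemma shows that $\Phi_n$ cannot cancel a saddle point.

\begin{lem}\label{le-nocancel}
Every point of $D^*$ has a neighbourhood on which
$\frac1n\log|A_n|\to0$ in measure.
\end{lem}

\begin{proof}
Call a point {\it good} if it has such a neighbourhood. This does
not depend on the choices made in (\ref{eq-A}).

Suppose that one of the discs $B$ contains a good point. The
functions $v_n=\frac1n\log|A_n|$ are subharmonic and at most $o(1)$
on $B$, and they tend to $0$ in measure on an open subset. By
Lemma~\ref{le-sub}, every subsequence has a further subsequence
which converges in $L^1_{\rm loc}(B)$ to a subharmonic function
$v\le0$ vanishing on that subset. The maximum principle gives $v=0$.
So all points of $B$ are good. As $D^*$ is connected, it remains to
find one good point.

For large $|c|$, the equation $c\psi(z)=1$ has a holomorphic
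solution $z(c)=1/c+O(c^{-2})$. Let
$\sigma(c)=(z(c),\log E(z(c)))$, and let $H(c)$ be its height. As
$c\to\infty$, the function $c\log E(z(c)e^{i\theta})$ of $\theta$
tends to $e^{i\theta}$, together with its first two derivatives.
Hence, for large $|c|$, the height on the circle $|z|=|z(c)|$ has a
unique and non-degenerate maximum, which is at $\sigma(c)$. So
$\gamma_0$ hangs from $\sigma(c)$, and $u(c)\le H(c)$ by
(\ref{eq-upper}).

For large $|c|$, both $u$ and $H$ are harmonic and equal to
$1+\log|c|+o(1)$. Thus $u-H$ is harmonic at $\infty$ and attains its
maximum $0$ there, so $u=H$ near $\infty$. Since $u_n\to u$ in
$L^1_{\rm loc}$, formula (\ref{eq-saddle}) shows that $z(c)$ is good
for large $|c|$.
\end{proof}

\begin{lem}\label{le-hang}
For almost every $c\in\C$, the cycle $\gamma_0$ hangs from a single
critical point at $c$, and the height of this point is at least
$U(c)$.
\end{lem}

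\begin{proof}
We first prove two claims.

\medskip
\noindent{\bf Claim 1}: For almost every $c$, the critical points of
$f_c$ are non-degenerate and have distinct heights.

Degenerate critical points occur for only countably many $c$. The
others lie in countably many holomorphic families $(z(c),w(c))$,
defined on discs with rational centres and radii. Along such a
family the derivative of the critical value is $w(c)$, and the
height is harmonic.

Suppose that two families on the same disc have equal heights on a
set of positive area. Then their heights are identical. This gives
$w_1=w_2$, and then $|z_1|=|z_2|$, so $z_2=\omega z_1$ for a
constant $\omega$. As $z_1$ is not constant, $E(\omega z)=E(z)$ for
all $z$. Hence $\omega=1$ and the families coincide. This proves the
claim.

\medskip
\noindent{\bf Claim 2}: Let $c\ne0$, and measure distances in $X$ by
the length element $|df_c|$. Then closed bounded subsets of $X$ are
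compact.

Consider first $D\setminus\{0\}$. The form $df_c$ has simple poles
at $0$ and at each $-x_j$, so these points are at infinite distance.
On the annulus $y^{-1/3}x_j\le|z|\le y^{-2/3}x_j$, inequality
(\ref{eq-gap}) gives
\[
|\psi(z)-j|\le2\sum_{k\ge0}\frac1{y^{-k-1/3}-1}=O(1).
\]
So the length needed to cross this annulus tends to infinity with
$j$. Thus $D\setminus\{0\}$ is a complete and locally compact length
space, and so is its covering space $X$. The claim follows from the
Hopf--Rinow theorem.

\medskip
By (\ref{eq-upper}), $U(c)>-\infty$ almost everywhere. Fix $c\ne0$
with this property and the property in Claim 1, and write $h=h_c$.
Choose $L>\max_{\gamma_0}h$ so that $h+\dist(\cdot,\gamma_0)$ does
not equal $L$ at any critical point, and put
\[
Y=\{x\in X: h(x)+\dist(x,\gamma_0)<L\}.
\]
By Claim 2, each set $Y\cap\{h\ge a\}$ with $a\in\R$ has compact
closure. This closure contains only finitely many critical points,
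and all of them lie in $Y$.

Consider the downward gradient flow of $h$ for the complete metric
$|df_c|^2+|dz|^2$. It has speed at most $1$, so it exists for all
time. Along a trajectory $\im f_c$ is constant, so the
$|df_c|$-length travelled equals the loss of height. Hence the flow
maps $Y$ into itself.

Let $b$ be the infimum of $\max_\gamma h$ over the cycles $\gamma$
homologous to $\gamma_0$ within $Y$. Then $b\ge U(c)$. Put
$Y^-=Y\cap\{h<b\}$. Choose $\varepsilon>0$ so that no critical point
in $Y$ has height in $(b,b+\varepsilon]$, and choose one of these
cycles $\gamma$ with $\max_\gamma h<b+\varepsilon$. Each trajectory
starting on $\gamma$ either enters $Y^-$, or tends to a critical
point of height $b$ in $Y$. If they all entered $Y^-$, then by
compactness the flow would carry $\gamma$ into $Y^-$, contradicting
the definition of $b$. So $Y$ contains a critical point $\sigma$ of
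height $b$, and it is unique by Claim 1.

Near $\sigma$ we have $h=b-(\re t)^2+(\im t)^2$. Let $Q\subset Y$ be
a small rectangle $\{|\re t|<2r,\ |\im t|<r\}$. A trajectory can
leave $Q$ only where $|\re t|=2r$, and there $h<b$. So the open set
$Y^-\cup Q$ is mapped into itself, and every trajectory starting on
$\gamma$ enters it. The flow therefore carries $\gamma$ into
$Y^-\cup Q$. By excision,
\[
H_1(Y^-\cup Q,\,Y^-)\cong H_1(Q,\,Q\cap Y^-),
\]
and this group is generated by $\alpha(\sigma)$. Hence $\gamma_0$ is
homologous within $Y$ to $m\alpha(\sigma)+\gamma'$, where $m$ is an
integer and $\gamma'$ is a chain in $Y^-$. Finally $m\ne0$, by the
definition of $b$.
\end{proof}

We can now identify the limit.

\begin{theo}\label{th-limit}
There is a unique compactly supported probability measure $\mu_p$
whose potential equals the function $U$ of {\rm(\ref{eq-U})} almost
everywhere. Its support has area zero, and $\mu_{G_n}\to\mu_p$
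weakly for every $p$-quasirandom sequence $(G_n)$.
\end{theo}

\begin{proof}
Let $c_0$ satisfy the conclusion of Lemma~\ref{le-hang}, with
critical point $\sigma$. By Lemmas~\ref{le-saddle}
and~\ref{le-nocancel}, $u_n(c)\to h_c(\sigma(c))$ in measure near
$c_0$. Hence $u(c)=h_c(\sigma(c))$ near $c_0$. So $u$ is harmonic
near $c_0$, and $u(c_0)\ge U(c_0)$.

Together with (\ref{eq-upper}), this shows that every subsequential
limit of $\mu_{G_n}$ has potential $U$ almost everywhere, and has a
support of area zero. Since $U$ depends only on $p$, and a measure
is determined by its potential, the result follows.
\end{proof}

\section{Real chromatic roots}\label{sec-real}

From here on, $u$ is the potential of $\mu_p$. For real $c$ the
relevant critical points can be found explicitly.

\begin{lem}\label{le-keyhole}
Let $c$ be real.
\begin{enumerate}
\item If $c<0$, then $\gamma_0$ hangs from a single point at $c$.
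\item If $c>c_p$, then $\gamma_0$ hangs from the point
$(s_0,\log E(s_0))$ at $c$.
\item If $0<c<c_p$, then $\gamma_0$ hangs from the two points
$(-s_1,\log|E(-s_1)|\pm\pi i)$ at $c$. If the same coordinate $t$ is
used for both, then $m_1=-m_2=\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
For real $c$, the height $c\log|E(z)|-\log|z|$ depends only on $z$.
At a real critical point we have $f_c''=c\psi'(z)/z\ne0$. So the
direction of steepest descent there is vertical if $c/z>0$, and
horizontal if $c/z<0$.

(i) There is a critical point $z\in(-x_1,0)$. As $c<0$, it is the
unique highest point of the circle about $0$ through it.

(ii) and (iii). Remove from the disc $|z|<s_0$ the ray
$(-\infty,-x_1]$ and very small closed discs about the zeros of $E$.
What remains is simply connected and contains $0$, so its boundary
lifts to a cycle homologous to $\gamma_0$. As $c>0$, the height on
the small circles is as low as we wish. The rest of the boundary
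lies on the circle $|z|=s_0$ and, if $s_0>x_1$, on the two banks of
the segment $[-s_0,-x_1]$.

On the circle, the unique highest point is $s_0$, with height
$g_0(c)$. By Lemma~\ref{le-cp}~(iii), a highest point of the segment
is either $-s_0$, which is lower than $s_0$, or $-s_1$, which has
height $g_1(c)$. Hence, by Lemma~\ref{le-cp}~(i) and (ii), the
highest points of the cycle lie over $s_0$ if $c>c_p$, and over
$-s_1$ if $c<c_p$. The two banks pass through $-s_1$ in opposite
directions, with $\im w=\pi$ on one and $\im w=-\pi$ on the other.
\end{proof}

\begin{lem}\label{le-axis}
We have $u=g_1$ on $(0,c_p)$, $u=g_0$ on $(c_p,\infty)$, and
$u(0)\ge-\log x_1$. The restriction of $\mu_p$ to $\R$ is Lebesgue
measure on $[0,c_p]$, and $c_p<1$.
\end{lem}

\begin{proof}
Apply Lemmas~\ref{le-saddle}, \ref{le-nocancel}
and~\ref{le-keyhole} at a real point $c_0$. If $c_0<0$ or $c_0>c_p$,
then $u$ is harmonic near $c_0$, and in the second case
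$u(c_0)=g_0(c_0)$.

If $0<c_0<c_p$, let $z(c)$ be the solution of $c\psi(z)=1$ near
$-s_1(c_0)$. The sum in (\ref{eq-saddle}) equals
\[
\pm2i\sin(\pi cn)\,\bigl(-E(z(c))\bigr)^{cn}z(c)^{-n}A_n(z(c)).
\]
So, near $c_0$,
\[
u(c)=\pi|\im c|+\re\bigl(c\log(-E(z(c)))\bigr)-\log|z(c)|.
\]
Thus $u(c_0)=g_1(c_0)$. The last two terms are harmonic, so near
$c_0$ the measure $\mu_p$ is Lebesgue measure on the real line.

By upper semicontinuity, $u(c_p)\ge g_0(c_p)$ and
$u(0)\ge\limsup_{c\downarrow0}g_1(c)\ge-\log x_1$. Hence $\mu_p$ has
no atom at $0$ or at $c_p$, and its restriction to $\R$ is as
stated. In particular $c_p\le1$. The sum of the chromatic roots of a
graph is its number of edges, so $\mu_p$ has mean $p/2$. Therefore
$\mu_p$ is not Lebesgue measure on $[0,1]$, and $c_p<1$.
\end{proof}

Lemma~\ref{le-axis} gives about $c_pn$ roots within $o(n)$ of the
real axis. To see that they are real, we use the fact that
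$P(G_n,\lambda)$ is exponentially smaller at the integers than the
potential predicts.

\begin{theo}\label{th-real}
Parts {\rm(ii)} and {\rm(iii)} of Theorem~\ref{main} hold.
\end{theo}

\begin{proof}
As $\R$ is closed, $\limsup\nu(G_n)/n\le\mu_p(\R)=c_p$. So by
Lemma~\ref{le-axis} it suffices to prove (iii). Fix $0<a<b<c_p$, and
choose $\delta>0$ with $g_1-g_0\ge4\delta$ on $[a,b]$. Below, $k$ is
an integer in $[an,bn]$ and $n$ is large.

By the last statement of Lemma~\ref{le-amp}, for $c=k/n$ the
integral (\ref{eq-int}) can be taken over any circle $|z|=x$ in $D$.
Hence $u_n(k/n)\le(k/n)\log E(x)-\log x+o(1)$. Using finitely many
radii $x$, we obtain
\begin{equation}\label{eq-small}
u_n(k/n)\le g_0(k/n)+\delta\qquad\mbox{for all }k.
\end{equation}
Fix a small $\eta>0$. By weak convergence and equicontinuity, we
have uniformly for $c\in[a,b]$
\[
1+\int\log\max(|c-\zeta|,\eta)\,d\mu_{G_n}(\zeta)
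\ge u(c)-o(1)=g_1(c)-o(1).
\]
Subtracting (\ref{eq-small}) gives
\begin{equation}\label{eq-deficit}
\sum_\lambda\log^+\frac{\eta n}{|k-\lambda|}\ge2\delta n
\qquad\mbox{for all }k,
\end{equation}
where $\lambda$ runs over the chromatic roots of $G_n$.

For a fixed root $\lambda$, the sum of $\log^+(\eta n/|k-\lambda|)$
over all $k$ with $|k-\lambda|\ge1/2$ is at most
\[
2\log(2\eta n)+2\int_0^{\eta n}\log\frac{\eta n}x\,dx\le3\eta n .
\]
There are $n$ roots. So there are at most $3\eta n/\delta$ integers
$k$ for which the roots with $|k-\lambda|\ge1/2$ contribute more
than $\delta n$ to (\ref{eq-deficit}). For every other $k$,
\begin{equation}\label{eq-near}
\sum_{|\lambda-k|<1/2}\log^+\frac{\eta n}{|k-\lambda|}\ge\delta n,
\end{equation}
and in particular the disc $|\lambda-k|<1/2$ contains a root.

These discs are disjoint. Since $\mu_p([a,b])=b-a$, together they
contain at most $(b-a+o(1))n$ roots. Hence, for at least
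$(b-a-6\eta/\delta-o(1))n$ integers $k$, inequality (\ref{eq-near})
holds and the disc contains exactly one root $\lambda$. This root is
simple, and it is real because the disc is invariant under
conjugation. By (\ref{eq-near}),
$|k-\lambda|\le\eta ne^{-\delta n}\le e^{-\delta n/2}$. Now (iii)
follows by taking $a$ and $b$ close to $0$ and $c_p$, and then
$\eta$ small.
\end{proof}

Weak convergence leaves room for $o(n)$ real roots beyond $c_pn$.
For random graphs we can exclude them, by finding a factor in
(\ref{eq-int}) which is bounded above and below.

\begin{theo}\label{th-random}
$\rho(G(n,p))/n\to c_p$ in probability.
\end{theo}

\begin{proof}
Let $G=G(n,p)$. The lower bound follows from Theorem~\ref{th-real}.
By Theorem~\ref{th-sokal} and compactness, it is enough to show that
each real $c_0>c_p$ has a neighbourhood on which $P(G,cn)$ has no
zero, with probability tending to $1$.

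For each pair $e=uv$ put $\xi_e=(p-a_{uv})/y$, so that
$1-a_{uv}=y(1+\xi_e)$. The $\xi_e$ are independent and bounded, with
mean $0$ and variance $p/y$. For a set $H$ of pairs, viewed as a
graph without isolated vertices, put $\xi^H=\prod_{e\in H}\xi_e$.
For a positive integer $\lambda$,
\[
P(G,\lambda)=\sum_H\xi^H\sum_\varphi y^{m(\varphi)}.
\]
Here $\varphi$ runs over the maps $V(G)\to\{1,\dots,\lambda\}$ which
are constant on each component of $H$, and $m(\varphi)$ is the
number of pairs of vertices with the same colour.

Let the components of $H$ have orders $k_1,\dots,k_s$, with sum $k$.
A colour class which contains $j$ prescribed vertices has
exponential generating function $E^{(j)}(z)=y^{\binom j2}E(y^jz)$ in
its other vertices. So the inner sum equals
$n!\,[z^n]E(z)^\lambda\theta_H$, where
\[
\theta_H=\frac{(n-k)!}{n!}\,z^k\sum_\pi(\lambda)_{|\pi|}
\prod_{S\in\pi}\frac{E^{(k_S)}(z)}{E(z)}.
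\]
In this formula $\pi$ runs over the partitions of $\{1,\dots,s\}$,
$k_S=\sum_{i\in S}k_i$, and $(\lambda)_j$ is the falling factorial.
The resulting identity for $P(G,\lambda)$ is polynomial in
$\lambda$. So we may put $\lambda=cn$, and (\ref{eq-int}) holds for
$G$ with $\Phi_n$ replaced by
\[
\Psi_n(z,c)=\sum_H\xi^H\theta_H,
\]
which is holomorphic on $D\times\C$. We compare $\Psi_n$ with
\[
\Pi_n(z,c)=\prod_e\Bigl(1+\frac{\tau\xi_e}n\Bigr)
=\sum_H\xi^H\Bigl(\frac\tau n\Bigr)^{|H|},
\qquad\mbox{where }\tau=\frac{cz^2E''(z)}{E(z)}.
\]
By orthogonality,
\begin{equation}\label{eq-L2}
\mathbb E\,|\Psi_n-\Pi_n|^2
=\sum_H(p/y)^{|H|}\,\bigl|\theta_H-(\tau/n)^{|H|}\bigr|^2 .
\end{equation}

Restrict $(z,c)$ to a compact set. We have $(n-k)!/n!\le(e/n)^k$,
and $\sum_\pi x^{|\pi|}\le(x+s)^s$ for $x\ge0$. So there is a
constant $C$ such that
\[
|\theta_H|\le\prod_{i=1}^sC^{k_i}n^{1-k_i}y^{\binom{k_i}2}.
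\]
The sum of $(p/y)^{|H|}$ over all graphs on a given set of $j$
vertices is $y^{-\binom j2}$. Hence, in the resulting bound for
$\sum_H(p/y)^{|H|}|\theta_H|^2$, the possible components of order
$j$ have total weight at most $C^{2j}n^{2-j}/j!$. It follows that
the non-matchings contribute $O(1/n)$ to this sum, and that the
matchings with $s$ edges contribute at most $C^{4s}/s!$.

Similarly, the graphs with $s$ edges contribute at most $C_1^s/s!$
to $\sum_H(p/y)^{|H|}|\tau/n|^{2|H|}$, for some constant $C_1$. For
fixed $s$, only a fraction $O(1/n)$ of them are non-matchings.
Finally, if $H$ is a matching with a fixed number $s$ of edges, then
$\theta_H=n^{-s}(\tau^s+O(1/n))$. These estimates show that
(\ref{eq-L2}) tends to $0$ uniformly on compact sets. By the mean
value inequality for holomorphic functions, the maximum of
$|\Psi_n-\Pi_n|$ on any compact set tends to $0$ in probability.

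Now $\log\Pi_n=\tau n^{-1}\sum_e\xi_e+O(1)$, and $n^{-1}\sum_e\xi_e$
has mean $0$ and bounded variance. So for each compact set and each
$\varepsilon>0$ there is $M$ such that, for large $n$, we have
$1/M\le|\Psi_n|\le M$ on that set with probability at least
$1-\varepsilon$.

By Lemma~\ref{le-keyhole}~(ii), Lemma~\ref{le-saddle} applies at
$c_0$ with $\ell=1$. Its proof is unchanged if $\Psi_n$ replaces
$\Phi_n$, and $\delta$, $N$ and $K$ depend only on $p$ and $c_0$.
Suppose that $1/M\le|\Psi_n|\le M$ on a fixed compact neighbourhood
of $K$ and of the arcs used in (\ref{eq-A}). With $a=z_1(c)$,
Laplace's method gives, uniformly on $N$,
\[
A_n(a)=\frac1{2\pi i}\sqrt{\frac\pi n}\,
\Bigl(\Psi_n(a,c)\,\frac{Z_a'(0)}a+O(Mn^{-1/2})\Bigr).
\]
So for large $n$ the main term of (\ref{eq-saddle}) exceeds the
error term in modulus, and $P(G,cn)\ne0$ on $N$. As $\varepsilon$ is
arbitrary, the theorem follows.
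\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Graphs of small density}

Let $W$ be the principal branch of the inverse of $t\mapsto te^t$,
defined on $\Omega=\C\setminus(-\infty,-1/e]$. Its range contains
the open unit disc. Put $L_p(\omega)=p\log E(\omega/p)$, recalling
that $E$ and the $x_j$ depend on $p$.

\begin{lem}\label{le-lambert}
We have $px_1\ge1/e$. As $p\to0$, we have $px_1\to1/e$, and
$L_p\to W+W^2/2$ locally uniformly on $\Omega$.
\end{lem}

\begin{proof}
By the exponential formula, $\log E(z)=\sum_{k\ge1}C_kz^k/k!$, where
$C_k$ is the sum of $(-p)^{|H|}$ over the edge sets $H$ of connected
graphs on $\{1,\dots,k\}$. Penrose's inequality (see~\cite{sok01})
states that $|C_k|\le k^{k-2}p^{k-1}$. So $px_1\ge1/e$, and for
$|\omega|<1/e$,
\[
L_p(\omega)\to\sum_{k\ge1}(-1)^{k-1}k^{k-2}\frac{\omega^k}{k!}
=W(\omega)+\frac{W(\omega)^2}2 .
\]
Since $\sum_j1/x_j=1$, the derivatives
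$L_p'(\omega)=\sum_jx_j^{-1}(1+\omega/(px_j))^{-1}$ are locally
uniformly bounded on $\Omega$. So the convergence extends to
$\Omega$ by Vitali's theorem. If $px_1\ge1/e+\varepsilon$ along a
sequence, then the same argument would extend the limit
holomorphically across $-1/e$. This is impossible, because its
derivative $W(\omega)/\omega$ has a branch point there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-small}]
The rescaled measure has potential
$V_p(\kappa)=u(p\kappa)-\log p$. It is supported in $|\kappa|\le8$,
by Theorem~\ref{th-sokal} applied to $G(n,p)$. Let $V$ be the
potential of a weak limit along some sequence $p\to0$.

Apply (\ref{eq-upper}) with the cycle $z=te^t/p$, $|t|=r<1$. Letting
$p\to0$ and then $r\to1$, we obtain from Lemmas~\ref{le-sub}
and~\ref{le-lambert} that
\[
V(\kappa)\le\max_{|t|=1}\,\re\bigl(\kappa(t+t^2/2)-t\bigr).
\]
For $\kappa=e^{i\theta}$ and $t=e^{i\phi}$,
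\[
1-\tfrac12\re\kappa-\re\bigl(\kappa(t+t^2/2)-t\bigr)
=(1+\cos\phi)(1-\cos(\theta+\phi))\ge0 .
\]
So on the unit circle $V$ is at most the common value of
\[
F_0(\kappa)=1+\log|\kappa|-\re\frac1{2\kappa}
\qquad\mbox{and}\qquad
F_1(\kappa)=1-\frac{\re\kappa}2 .
\]
By Lemmas~\ref{le-sub}, \ref{le-axis} and~\ref{le-lambert},
$V(0)\ge\limsup(-\log(px_1))=1=F_1(0)$. Also $V-F_0$ is harmonic at
$\infty$ and vanishes there. The maximum principle now gives $V=F_1$
inside the circle and $V=F_0$ outside it. This is the potential of
$(1+\cos\theta)\,d\theta/2\pi$, which proves the convergence of the
measures.

It remains to consider $c_p$. We claim that, locally uniformly for
$\kappa>0$,
\begin{equation}\label{eq-gi}
g_i(p\kappa)-\log p\le F_i(\kappa)+o(1)\qquad(i=0,1).
\end{equation}
For $i=0$, take $x=e^{1/\kappa}/(p\kappa)$ in (\ref{eq-g}). For
$i=1$, the maximum of $|E(-x)|$ on $(x_1,x_2)$ is
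\[
|E(-x_1/y)|=\int_{x_1}^{x_1/y}E(-yx)\,dx
\le\frac{px_1}y\,E(-yx_1).
\]
For fixed $\omega\in(0,1/e)$ and small $p$ we have
$p\log E(-yx_1)\le L_p(-\omega)$. The limit of the right side tends
to $-1/2$ as $\omega\to1/e$. Since $-\log(px_1)\le1$, this proves
(\ref{eq-gi}).

For $\kappa>0$, the difference $F_0-F_1$ has the sign of $\kappa-1$,
so $V=\max(F_0,F_1)$ there. The integral of $V_p$ over any fixed
bounded interval tends to that of $V$, because
$\int_a^b\log|\kappa-\zeta|\,d\kappa$ is continuous in $\zeta$. If
$c_p/p\le1-\varepsilon$ along a sequence, then Lemma~\ref{le-axis}
and (\ref{eq-gi}) give $V_p\le F_0+o(1)$ on $(1-\varepsilon,1)$,
where $F_0<V$. This is a contradiction. In the same way,
$c_p/p\ge1+\varepsilon$ would give $V_p\le F_1+o(1)$ on
$(1,1+\varepsilon)$, where $F_1<V$. Hence $c_p/p\to1$.
\end{proof}

\noindent{\bf Remark}: Formula (\ref{eq-U}) determines the non-real
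part of $\mu_p$, but we have not determined the shape of its support
for fixed $p$. Nor have we settled the convergence question
of~\cite{cfhh} for dense sequences which are not quasirandom. For
those, the integral (\ref{eq-int}) has to be replaced by one in
several variables, and the set of critical points used in
Lemma~\ref{le-nocancel} need not be connected.

\begin{prob}\label{prob2}
Is the support of $\mu_p$ always the union of $[0,c_p]$ and a single
arc through $c_p$?
\end{prob}

\end{document}
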